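\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bE}{\mathbb E}

\title[Supersonic reacting Euler flows in long rough ducts]{Two-dimensional steady supersonic reacting Euler flows in long rough ducts: existence up to choking and the emergence of wall friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady supersonic exothermically reacting Euler flow between two walls whose slopes and curvatures are at most $\delta$. The total variation of the slopes, the change of cross section and the heat release need not be small. We first construct an entropy solution whose variation across the duct is $O(\sqrt\delta)$ and which, on the length scale of the reaction, can be continued until it is nearly sonic. We then find the quasi-one-dimensional limit for walls with random roughness of size $\delta$. Over distances of order $\delta^{-2}$ the classical nozzle equations are in general wrong by an amount of order one. With high probability the flow is instead uniformly $O(\sqrt\delta)$-close to the solution of the nozzle equations with an explicit friction term. In a straight duct without reaction this derives Fanno flow from the inviscid equations.
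\end{abstract}
\maketitle

\section{Introduction}

This paper asks how far a steady supersonic flow of a reacting gas can be continued along a planar duct, and which one-dimensional model describes it. The flow obeys
\begin{equation}\label{euler}
\begin{cases}
(\rho u)_x+(\rho v)_y=0,\\
(\rho u^2+p)_x+(\rho uv)_y=0,\\
(\rho uv)_x+(\rho v^2+p)_y=0,\\
(\rho uB)_x+(\rho vB)_y=q_0k\rho\phi(T)Z,\\
(\rho uZ)_x+(\rho vZ)_y=-k\rho\phi(T)Z.
\end{cases}
\end{equation}
The unknown $U=(u,v,p,\rho,Z)$ consists of the velocity, pressure, density and mass fraction of unburnt gas. The heat of reaction is $q_0>0$ and the reaction rate is $k\phi(T)$. The gas is ideal and polytropic with exponent $\gamma>1$:
\[
p=\rho T,\qquad c^2=\gamma T,\qquad S=\frac{\log(p\rho^{-\gamma})}{\gamma-1},\qquad B=\frac{u^2+v^2}2+\frac{c^2}{\gamma-1}.
\]
We write $M=\sqrt{u^2+v^2}/c$ for the Mach number and $\beta=\sqrt{M^2-1}$.

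The duct is $\{x>0,\ g_-(x)<y<g_+(x)\}$. Fix $A_0>0$ and a state $U^0=(u^0,0,p^0,\rho^0,Z^0)$ with $u^0>c^0$. Our hypotheses involve a small parameter $\delta$.
\begin{itemize}
\item[(H1)] The walls are of class $C^{1,1}$, with $|g_\pm'|+|g_\pm''|\le\delta$ and $A_0\le g_+-g_-\le A_0^{-1}$.
\item[(H2)] The inflow $U_0(y)$ has unit mass flux, $0\le Z_0\le1$, and $\sup|U_0-U^0|+\TV U_0\le\sqrt\delta$.
\item[(H3)] The function $\phi$ is smooth and nonnegative on $(0,\infty)$, and $0\le k\le\delta$.
\end{itemize}
The condition on the mass flux only fixes the unit of density. We impose
\begin{equation}\label{ibc}
U(0,y)=U_0(y),\qquad v=ug_\pm'(x)\quad\text{on }y=g_\pm(x).
\end{equation}

\begin{definition}
An entropy solution on $0<x<x_*$ is a bounded function $U$ of locally bounded variation which solves \eqref{euler} in distributions, satisfies \eqref{ibc} in the sense of traces, and obeys
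$(\rho uS)_x+(\rho vS)_y\ge q_0k\rho\phi(T)Z/T$.
\end{definition}

The first result says that the approach to sonic speed, known as choking, is the only obstruction to existence.

\begin{theorem}\label{thm1}
Let $X>0$ and $1<M_*<u^0/c^0$. There are constants $\delta_0,C>0$ with the following property. Assume {\rm(H1)--(H3)} with $\delta\le\delta_0$, and put $x_{\max}=X/k$, or $x_{\max}=\infty$ if $k=0$. Then there is an entropy solution with $u>c$ on an interval $0<x<x_*$, where $0<x_*\le x_{\max}$, such that
\begin{equation}\label{tv}
\TV U(x,\cdot)+\sup|v(x,\cdot)|\le C\sqrt\delta .
\end{equation}
Either $x_*=x_{\max}$, or $M<M_*$ on the whole section $x=x_*$.
\end{theorem}

The second result, which is our main goal, identifies the flow when the walls are rough.
\begin{itemize}
\item[(H4)] We have $k=\delta^2$ and
\[
g_\pm(x)=\bar g_\pm(\delta^2x)+\delta\big(\eta_\pm(x)-\eta_\pm(0)\big).
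\]
The fixed functions $\bar g_\pm$ have bounded first and second derivatives, $A=\bar g_+-\bar g_-$ is positive, and $\rho^0u^0A(0)=1$. The random function $\eta=(\eta_-,\eta_+)$ on $\mathbb R$ has mean zero, and its $C^{1,1}$ norm is bounded by a deterministic constant. Its law is invariant under integer shifts. For some integer $\ell_0\ge1$ and every $x$, its restrictions to $(-\infty,x]$ and $[x+\ell_0,\infty)$ are independent.
\end{itemize}
An example is a row of identical smooth bumps with independent, identically distributed, bounded and centred heights. For $i,j\in\{-,+\}$ and $\Lambda>0$, set
\begin{equation}\label{friction}
\begin{gathered}
\Gamma_{ij}(s)=\int_0^1\bE\big[\eta_i'(x)\eta_j'(x+s)\big]\,dx,\\
\cF(\Lambda)=\sum_{n\ \rm even}(\Gamma_{--}+\Gamma_{++})(n\Lambda)-2\sum_{n\ \rm odd}\Gamma_{-+}(n\Lambda).
\end{gathered}
\end{equation}
The sums run over $n\in\mathbb Z$ and have finitely many nonzero terms. We shall see that $\cF\ge0$. In the variable $\xi=\delta^2x$, the quasi-one-dimensional model with friction is
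\begin{equation}\label{model}
\begin{cases}
(\rho uA)_\xi=0,\\
\big((\rho u^2+p)A\big)_\xi=pA'-\dfrac{\rho u^2}{\beta}\,\cF(\beta A),\\
(\rho uBA)_\xi=q_0A\rho\phi(T)Z,\\
(\rho uZA)_\xi=-A\rho\phi(T)Z,
\end{cases}
\qquad v=0.
\end{equation}
Let $U_A(\xi)$ be its solution with $U_A(0)=U^0$.

\begin{theorem}\label{thm2}
Assume {\rm(H2)--(H4)}, and suppose that $U_A$ exists and is supersonic on $[0,X]$. There is a constant $C$, independent of $\delta$, such that the following holds for $1\le r\le(C\sqrt\delta)^{-1}$. With probability at least $1-Ce^{-r^2/C}$, problem \eqref{euler}--\eqref{ibc} has an entropy solution on $0<x<X\delta^{-2}$, and
\[
\sup_{x,y}\big|U(x,y)-U_A(\delta^2x)\big|\le Cr\sqrt\delta .
\]
\end{theorem}

\begin{remark}
For $\eta=0$, system \eqref{model} is the classical nozzle model. For constant $A$ and $Z=0$, it is Fanno's model of adiabatic flow with friction:
\[
\frac{dM^2}{d\xi}=-\frac{\gamma M^4\big(2+(\gamma-1)M^2\big)}{A\beta^3}\,\cF(\beta A).
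\]
Thus walls that tend to parallel lines in $C^{1,1}$ can slow an inviscid flow by an amount of order one. If $\beta A\ge\ell_0$, then $\cF$ is the sum of the mean square slopes of $\eta_\pm$, and the friction is Ackeret's wave drag \cite{Ack}. The other terms in \eqref{friction} come from echoes, since a Mach wave crosses the duct in the distance $\beta A$.
\end{remark}

In the regime of Theorem \ref{thm2} the total variation of $g_\pm'$ is typically of order $\delta^{-1}$, and the entropy produced by shocks is of order one. The main task is to show that this entropy is deposited evenly across the duct. We measure the concentration of waves by cubic functionals, on windows of length comparable to $\delta^{-1/2}$. These functionals show that the variation of the contact waves grows, relative to the total variation, no faster than the mean entropy. The spreading of rarefactions then bounds the acoustic waves. With \eqref{tv} in hand, a duality argument computes the wall pressure to second order. The nonlinear terms are as large as the drag itself, but to leading order they are determined upstream and have conditional mean zero. We do not address uniqueness, the sharpness of the exponent in \eqref{tv}, or the flow after choking.

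The nozzle model goes back to classical gas dynamics \cite{CF}. The closest earlier work is that of Xiang, Zhang and Zhao \cite{XZZ}, who justified it, with a quadratic error for the averages, between one wall and a strong contact discontinuity. They assume that the data and the wall slope have small total variation, so the flow stays near a piecewise constant state. Their estimates rely on the loss of strength that a wave suffers on reflection at the contact discontinuity. Other existence results for reacting flows \cite{CW,CXZ,CKZ} also concern perturbations of small total variation, in domains from which waves escape.

Between two walls no wave escapes, and one meets the resonance of sound and entropy waves described by Majda and Rosales \cite{MR}. For the related unsteady periodic problem, Temple and Young \cite{TY} proved that the variation grows at most exponentially. Qu and Xin \cite{QX} obtained the life span $a^{-2}$ for data of variation $a$. Here $a=\sqrt\delta$, the required length is $a^{-4}$, and the walls force the flow all along it. Friction terms are standard in the theory of ducts \cite{Sha,YZ}, where they are postulated. We know of no earlier rigorous derivation of one from the Euler equations.

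Several tools are borrowed. Front tracking with generations follows \cite{Bre}, the tracing of waves follows \cite{Liu}, and the splitting of the reaction follows \cite{CW}. The cubic interaction estimates are of the kind used in \cite{GL,TY}, and the spreading of rarefactions between characteristics is the idea of Glimm and Lax \cite{GL}. A response of size $\sqrt\delta$ to forcing of size $\delta$ appears in Chester's theory of resonant tubes \cite{Che}. That a random force fixes the mean dissipation is familiar from Burgers turbulence \cite{EKMS}.

Section \ref{s2} contains the local estimates. Section \ref{s3} constructs approximate solutions and proves Theorem \ref{thm1}. Section \ref{s4} proves Theorem \ref{thm2}.

\section{Local estimates for the steady reacting Euler equations}\label{s2}

Fix a bounded open set $\cO$ of triples $(u,p,\rho)$ whose closure lies in $\{p,\rho>0,\ u>c\}$. All states lie in a small fixed neighbourhood of $\{(u,p,\rho)\in\overline\cO,\ v=0,\ 0\le Z\le1\}$. Unless stated otherwise, the constants in $C$, $O(\cdot)$ and $\lesssim$ depend only on $\cO$ and the gas.

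\subsection{Lagrangian form and elementary wave curves}
Let $d\psi=\rho u\,dy-\rho v\,dx$ and $\theta=\arctan(v/u)$. The duct becomes the strip $0<\psi<1$, and \eqref{euler} becomes
\begin{equation}\label{lag}
W(U)_x+H(U)_\psi=kG(U),
\end{equation}
where
\begin{gather*}
W=\Big(\frac1{\rho u},\ u+\frac p{\rho u},\ v,\ B,\ Z\Big),\qquad H=(-\tan\theta,\ -p\tan\theta,\ p,\ 0,\ 0),\\
G=\frac{\phi(T)Z}{u}\,(0,0,0,q_0,-1).
\end{gather*}
The wall conditions are $\tan\theta=g_-'$ at $\psi=0$ and $\tan\theta=g_+'$ at $\psi=1$. The entropy inequality is $S_x\ge kG_4/T$. For bounded solutions with $\rho u$ bounded below, the change of variables is bi-Lipschitz and the two formulations are equivalent \cite{Wag}. We regard $x$ as time. Direct calculation gives
\begin{equation}\label{gibbs}
\begin{gathered}
T\,dS=dW_4-u\,dW_2+pu\,dW_1-v\,dW_3,\\
\frac{dp}{dW_1}=-\frac{\rho^2u^3}{\beta^2}\quad\text{if }v=0,\ dS=dB=0.
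\end{gathered}
\end{equation}
In particular $W$ is a system of local coordinates.

The eigenvalues are $0$, which is triple, and
$\lambda_\pm=\pm\rho c/\cos(\theta\pm\arcsin M^{-1})$.
Put $s=(S,B,Z)$ and $z_\pm=\theta\mp\varpi(M)$, where $\varpi$ is the Prandtl--Meyer angle. Both $(p,\theta,s)$ and $(z_+,z_-,s)$ are coordinates. We use the following classical facts \cite{CF,Lax}.

A jump of $s$ at fixed $(p,\theta)$ is a stationary contact discontinuity. The acoustic fields are genuinely nonlinear, with $\partial\lambda_\pm/\partial z_\pm\ge\alpha_0>0$. In the coordinates $(z_+,z_-,s)$, a $\pm$ wave with lower state $U$ and strength $\sigma=[z_\pm]$ has upper state
\begin{equation}\label{curve}
\Psi_\pm(\sigma;U)=U+\sigma e_\pm+\langle\sigma\rangle^3f_\pm(\sigma,U),\qquad \langle\sigma\rangle=\max\{-\sigma,0\}.
\end{equation}
Here $e_\pm$ is the unit vector of $z_\pm$, and $f_\pm$ is smooth with vanishing $z_\pm$, $B$ and $Z$ components. The wave is a rarefaction if $\sigma>0$ and a shock if $\sigma<0$. A shock raises $S$ by an amount comparable to $|\sigma|^3$. The reflection $(\psi,\theta)\mapsto(-\psi,-\theta)$ exchanges the two families and preserves strengths.

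\subsection{Local interaction estimates}
An \emph{acoustic front} is a jump of the form \eqref{curve}, and its size is $|\sigma|$. A \emph{stationary front} is any small jump with speed zero. Its strength is $(b,d)$, where $b=[s]$ and $d=[(p,\theta)]$, and its size is $|b|+|d|$. We call $d$ its \emph{defect}.

By the implicit function theorem, a small jump is resolved uniquely into a $-$ wave, a stationary front with prescribed small defect, and a $+$ wave. The strengths are $C^{1,1}$ functions of the data. Likewise, a small mismatch of $\theta$ at a wall is resolved by one acoustic wave. The \emph{change} in a family is its outgoing strength minus the sum of its incoming strengths.

\begin{lemma}\label{inter}
Resolve each interaction keeping the incoming defect, which is zero if no stationary front takes part.
\begin{itemize}
\item[(a)] For acoustic fronts $\sigma,\sigma'$ of one family, all changes are $O(|\sigma\sigma'|(|\sigma|+|\sigma'|))$.
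\item[(b)] For opposite families, all changes are $O(|\sigma\sigma'|(\sigma^2+\sigma'^2))$.
\item[(c)] For an acoustic front $\sigma$ and a stationary front of size $\varrho$, the acoustic changes are $O(\varrho|\sigma|)$ and the change of $b$ is $O(\varrho|\sigma|^3)$.
\item[(d)] A front $\sigma$ is reflected from a straight wall with strength $\sigma+O(\langle\sigma\rangle^3)$.
\end{itemize}
\end{lemma}

\begin{proof}
The cubic term $F(\sigma,U)$ in \eqref{curve} satisfies $|\partial_\sigma^2F|\lesssim|\sigma|$ and $|\partial_UF|\lesssim|\sigma|^3$. In (a) the upper state differs from $\Psi_\pm(\sigma+\sigma';U)$ by
\[
F(\sigma,U)+F(\sigma',U')-F(\sigma+\sigma',U),\qquad |U'-U|\lesssim|\sigma|.
\]
In (b), exchanging the fronts only moves the base points of their cubic terms, by $O(|\sigma'|)$ and $O(|\sigma|)$. Both claims follow because the resolution is Lipschitz.

In (c) the changes vanish if $\sigma=0$ or $\varrho=0$, so they are $O(\varrho|\sigma|)$. The total jump of $s$ is $b$ plus the $s$ components of the cubic terms. The reflected strength is $O(\varrho|\sigma|)$. The strength and base point of the transmitted wave move by $O(\varrho|\sigma|)$ and $O(\varrho)$. Hence $b$ changes by $O(\varrho|\sigma|^3)$.

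In (d) the two fronts carry the same jump of $\theta=(z_++z_-)/2$, which is $\sigma/2+O(\langle\sigma\rangle^3)$.
\end{proof}

We also use Glimm's estimate \cite{Gli}. If several adjacent fronts are replaced by one jump, resolved with zero defect, then the changes are bounded by a constant times the sum of the defects and of the pairwise products of the sizes.

\subsection{Local estimates on the reacting step}
A reacting step of length $\ve$ replaces $U$ by the state $\tilde U$ with $W(\tilde U)=W(U)+k\ve G(U)$.

\begin{lemma}\label{react}
For small $\ve$ the step preserves $v$ and the bounds $0\le Z\le1$, and it changes $S$ by $k\ve G_4/T+O(k^2\ve^2)$. Suppose it is applied on both sides of a front of size $\varrho$, and the jump is resolved again with the same defect. Then all changes are $O(k\ve\varrho)$.
\end{lemma}

\begin{proof}
The first statements follow from the form of $G$ and from \eqref{gibbs}. The map $U\mapsto\tilde U-U$ is $O(k\ve)$ in $C^1$. So the jump moves by $O(k\ve\varrho)$ and the lower state by $O(k\ve)$. The strengths are $C^{1,1}$ and vanish with the jump and the defect, which gives the last statement.
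\end{proof}

\section{Entropy solutions up to choking}\label{s3}

\subsection{The front tracking scheme}
Let $x_{\max}$ be finite. We divide the $x$-axis into \emph{windows} $[t_n,t_{n+1}]$ of integer length, with $t_0=0$. Their lengths are chosen in Section \ref{global}. Fix an integer $n_1\ge x_{\max}+1$. For a large integer $\iota$, the accuracy in the $n$th window is
\[
\ve_n=2^{-\iota2^{n_1-n}},\qquad\text{so that }\ve_n=\ve_{n+1}^2 .
\]
The symbol $o(1)$ denotes a quantity that tends to zero as $\iota\to\infty$, for fixed $\delta$ and $x_{\max}$, uniformly in the walls. In a given window we write $\ve=\ve_n$, $\ve'=\ve_{n+1}$ and $L=t_{n+1}-t_n$. The approximate solution is again called $U$. Its \emph{mean state} is the average of $(u,p,\rho)$ over $\psi$.

\smallskip\noindent\emph{Restart.} At $t_n$ choose points $0=y_0<\psi_1<y_1<\dots<\psi_N<y_N=1$, with $N\lesssim1/\ve$ and no front at any $y_j$. We require that each \emph{cell} $(y_{j-1},y_j)$ has length at most $\ve$, and that the fronts in it, apart from one at $\psi_j$, have total size at most $\ve$. With $\psi_0=0$ and $\psi_{N+1}=1$, replace $U$ on $(\psi_j,\psi_{j+1})$ by $U(t_n-,y_j)$. Resolve the new jumps with zero defect. At $t_0$ we treat $U_0$ in the same way, using variation in place of size. We then set $\theta$ in the two outer pieces equal to the wall angles, rounded to multiples of $\delta\ve$.

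\smallskip\noindent\emph{Fronts.} An outgoing front \emph{continues} the incoming fronts of its family, or the incident front in a reflection. A continuing front is kept even if its strength is zero. A rarefaction stronger than $\ve$ is divided into fronts of strength at most $\ve$. The first of these has strength $\ve$, and it is the continuing front if there is one.

The speed of an acoustic front with $\sigma\ne0$ lies strictly between the characteristic speeds on its two sides. For a shock it is also within $\ve$ of the exact speed. For $\sigma=0$ it is within $\ve$ of the characteristic speed. Two fronts of one family with positive strengths therefore never collide. After each event we choose the speeds anew, so that collisions are binary and all events occur at distinct times.

\smallskip\noindent\emph{Collisions.} Let $2^{-i_*}=\ve$. Fronts leaving a restart have generation $1$. A continuing front has the least generation of those it continues. A new front at a collision has generation $\min\{i_*,1+i\}$, where $i$ is the larger incoming generation. If $i<i_*$, the collision is resolved as in Lemma \ref{inter} and is called \emph{exact}. Otherwise it is \emph{simplified}: the acoustic strengths are kept, or added if they belong to one family, and the mismatch is put into a stationary front at the collision point. Reflections are always exact.

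\smallskip\noindent\emph{Grid times.} At the times $t_n+(j+\frac12)\ve$ we perform a reacting step. We also reset the wall angles to the current values of $\arctan g_\pm'$, rounded to multiples of $\delta\ve$. All jumps are resolved again, keeping their defects, and new fronts have generation $1$. Each wall emits a wave of size $O(\delta\ve)$.

\smallskip
All choices are made by a fixed rule that uses only the past. Thus $U$ up to time $x$ depends only on finitely many rounded wall angles at times not exceeding $x$.

To trace the waves, we place a \emph{particle} on each front leaving the restart, with weight equal to its size. At each later event, a particle is born on each outgoing front. Its weight is the norm of the difference between the strength of that front and the sum of the strengths it continues. Particles follow the continuing fronts. The size of a front is then at most the total weight it carries.

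Let $V_n$ and $J_n$ be the total sizes of the acoustic and stationary fronts just after the restart at $t_n$. Throughout Sections 3.1--3.3 we assume that the mean state at $t_n$ lies in $\cO$ and that
\begin{equation}\label{window}
V_n+J_n\le\Delta,\qquad L\Delta\le\kappa,\qquad k\le\delta\le\Delta^2 .
\end{equation}
Here $\kappa$ is a small constant depending only on $\cO$ and the gas. The implicit constants do not depend on $\kappa$, $\Delta$ or $L$.

\begin{lemma}\label{scheme}
The scheme is defined on the window and has finitely many events. The total weight of all particles is at most $2\Delta$. The weight born in simplified collisions is at most $\ve$, and so is the total defect. All states lie within $C\kappa$ of each other, and $|\theta|\lesssim\Delta$.
\end{lemma}

\begin{proof}
Multiply the weight of each particle by $2^i$, where $i$ is the generation of its front at its birth. Let $\hat w$ be the sum of these modified weights up to a given event. A front of generation $i$ and size $\varrho$ carries modified weight at least $2^i\varrho$. A collision creates weight bounded by $C$ times the product of the two sizes, on fronts whose generation is at most the sum of the two generations. Two particles meet at most $CL$ times, and each is reflected at most $CL$ times. Lemmas \ref{inter} and \ref{react} therefore bound the modified weight after the next event by
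\[
2\Delta+CL\big(\hat w^2+\hat w^3+k\hat w+\delta\big).
\]
By \eqref{window} and induction, $\hat w\le3\Delta$, so the total weight is at most $2\Delta$.

During this induction the variation is $O(\Delta)$, and the mean state moves by $O(L(\Delta+k))=O(\kappa)$. So the states stay in the neighbourhood fixed in Section \ref{s2}, and the wall condition bounds $\theta$. A simplified collision involves a front of generation $i_*$. Hence these collisions create weight at most $C2^{-i_*}L\Delta^2\le\ve$.

Between consecutive grid times, follow each front until it is absorbed, letting a front of least generation survive a merger. Two such lines meet a bounded number of times. By induction on the generation, there are finitely many lines of generation less than $i_*$. So there are finitely many exact collisions, and hence finitely many acoustic lines. Every new stationary line starts at a meeting of two acoustic lines. The number of events is therefore finite.
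\end{proof}

\subsection{Tubes and concentration functionals}
Extend $U$ from $\psi\in(0,1)$ to $\zeta\in\mathbb R$ by reflection across the walls, with $\theta$ odd. The extension has period $2$. Each acoustic front appears once per period moving to the right, and once moving to the left. A reflected front becomes a continuation across an integer line. On these lines $\theta$ jumps by $O(\delta)$. We call these jumps, the stationary fronts and the left-moving fronts \emph{transversal}. We use the time $t=x-t_n\in[0,L]$.

Let $\mu_n$ be the periodic measure whose atoms are the strengths of the right-moving waves leaving the restart at $t_n$. Let $\tilde\mu$ be the measure formed in the same way by the right-moving fronts just before the restart at $t_{n+1}$. Glimm's estimate in each cell $\mathfrak c$ of that restart gives
\begin{equation}\label{restart}
\sum_{\mathfrak c}|\mu_{n+1}(\mathfrak c)-\tilde\mu(\mathfrak c)|\lesssim\ve',\qquad |\mu_{n+1}(I)-\tilde\mu(I)|\lesssim\ve' .
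\end{equation}
The sum is over one period, and $I$ is any interval of bounded length. The restart also changes $U$ by $O(\ve')$ uniformly, and increases the total acoustic and stationary sizes by at most $C\ve'$.

Fix a \emph{terminal time} $\ell\in[L/2,L]$ at which there is no collision and no grid time. The \emph{tree} of a right-moving front at time $\ell$ consists of all the fronts that it continues, directly or indirectly. Since fronts are never deleted, each right-moving front before time $\ell$ lies in exactly one tree. Trees do not cross, so they are ordered.

Take a point at time $\ell$, together with a side if it lies on a right-moving front. It divides the trees into a left and a right class. Starting from it, draw a curve backward in time with speed $\lambda_+(U)$, constrained to stay weakly between the two classes. Going backward, the constraints are continuous, except that they relax when the birth of a front is passed. The curve crosses the transversal fronts. By our choice of speeds it is never pressed against a shock. It may be pressed against a front with $0\le\sigma\le\ve$, and then it follows that front.

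We call this polygonal curve a \emph{cut}. Its speed is $\lambda_+(U)+O(\ve)$, where $U$ is the adjacent state between the two classes. Two cuts cannot cross: any right-moving front between them separates them, and if there is none they obey the same rule.

The \emph{tube} $\cT$ of an interval $I$ at time $\ell$ is the region between the cuts from the ends of $I$. The sides are chosen so that $\cT$ contains exactly the trees ending in $I$. The interval may be a point, so each tree has its own tube, of terminal width zero. For a tube we use the following notation:
\begin{itemize}
\item $\omega(t)$ is its width divided by $L$, with minimum $\omega_*$ and maximum $\omega^*$;
\item $m(t)$ is the sum of the strengths of its right-moving fronts, and $m=m(\ell)$;
\item $w$ is the total weight of the particles on its trees, and $\nu$ is the part born at times $t>0$;
\item $\Xi(t)$ is the total size of the transversal fronts inside it.
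\end{itemize}
A \emph{family} is a finite set of tubes whose terminal intervals are disjoint and lie in a bounded number of periods. We write $\|\cdot\|$ for the $\ell^3$ norm over a family. Let $\alpha\ge\alpha_0$ be the value of $\partial\lambda_+/\partial z_+$ at some state of the window.

\begin{lemma}\label{width}
For $t,t'\in[0,\ell]$ we have $|m(t)-m|\le\nu$ and
\begin{equation}\label{wid}
\Big|\omega(t')-\omega(t)-\alpha m\frac{t'-t}L\Big|\lesssim\nu+\kappa w+\ve+\frac1L\int_0^\ell\Xi .
\end{equation}
The last term is $O(\kappa\omega^*)$.
\end{lemma}

\begin{proof}
The sum $m(t)$ changes only at births, by at most the weight born. Summing the jumps of $\lambda_+$ across the tube gives
\[
L\omega'(t)=\alpha m(t)+O\big(\kappa w+\Xi(t)+\ve\big),
\]
which implies \eqref{wid}. At most $CL$ copies of a transversal particle or wall meet the tube, and each stays in it for a time $O(L\omega^*)$. Hence $\int\Xi\lesssim\Delta L^2\omega^*\le\kappa L\omega^*$.
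\end{proof}

For an atomic measure $\mu$ on the line and $K>0$, define
\[
[\mu]_K=\sup\Big(\sum_j\big(\mu(I_j)-K|I_j|\big)_+^3\Big)^{1/3}.
\]
The supremum is over finite sets of disjoint intervals, which may be points. For periodic measures we require the intervals to lie in an interval of length $2$. With $K_1=4/\alpha_0$, the \emph{concentration functionals} are
\[
P_n=[\mu_n^+]_{K_1/L},\qquad Q_n=[-\mu_n]_{K_1/L}.
\]
Intervals longer than $1$ contribute nothing to them, by \eqref{window}. So allowing a bounded number of periods only costs a constant factor.

We shall use three elementary facts.
\begin{itemize}
\item[(F1)] Splitting a nonnegative number into nonnegative parts does not increase the sum of cubes.
\item[(F2)] Let measures $\mu_j\ge0$ with $\sum\mu_j\le\mu$ be carried by closed intervals $I_j$ with disjoint interiors. Then $\|(\mu_j(I_j)-K|I_j|)_+\|\le3[\mu]_K$.
\item[(F3)] If $0\le x_j\le a_j+C\ve'$ with $a_j\ge0$, and $\sum x_j\le C$, then $\|x\|\le2\|a\|+o(1)$.
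\end{itemize}
For (F2), treat the interiors and the two sets of endpoints separately, using (F1) for the endpoints. For (F3), note that each $x_j$ is at most $2a_j$ or at most $2C\ve'$.

\subsection{Estimates in one window}
Let $Y$ be the sum of $w^3$ over the trees of one period, with terminal time $L$. Then $Y\lesssim\Delta^3$. Put $e=kL\Delta$. Let $\Phi(x)$ be the sum of $|\sigma|^3$ over the shocks at time $x$, and let $\bar\Phi_n$ be its average over the window.

\begin{lemma}\label{cubic}
The total weight born in exact collisions of types {\rm(a)} and {\rm(b)}, and on stationary fronts in those of type {\rm(c)}, is $O(Y)$. Consequently
\begin{equation}\label{J}
J_{n+1}\le J_n+C(Y+e)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Consider a tree of weight $w$. Two of its particles merge at most once. So its collisions of type (a) have $\sum|\sigma\sigma'|\le w^2$, and they create weight $O(w^3)$. The remaining contributions have the form $|\sigma|^3\varrho$, where $\sigma$ lies in a tree and $\varrho$ is the size of a transversal front. For a given tree their sum is at most $w^2\sum|\sigma|\varrho\lesssim w^3L\Delta$. Sum over the trees. Lemmas \ref{react} and \ref{scheme} then give \eqref{J}.
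\end{proof}

\begin{proposition}\label{conc}
Up to terms $o(1)$,
\begin{align}
Y^{1/3}&\lesssim P_n+Q_{n+1}+e,\label{cY}\\
P_{n+1}&\lesssim\kappa(P_n+Q_{n+1})+e,\label{cP}\\
Q_n&\lesssim\bar\Phi_n^{1/3}+P_n+\kappa Q_{n+1}+e.\label{cQ}
\end{align}
Here $P_{n+1}$ and $Q_{n+1}$ are defined with the length $L$ of the present window.
\end{proposition}

\begin{proof}
\emph{Step 1: the weight born in a tube.} The \emph{flux measure} of a line $\zeta=\rm const$ is the measure on the time axis with an atom $|\sigma|$ whenever a right-moving front of strength $\sigma$ reaches the line. Let $K_2\ge1$ be a constant, to be fixed in Step 3. Let $N$ be the supremum of $[F]_{K_2/L}$ over all restrictions $F$ of flux measures to time intervals of length one. We claim that in every family
\begin{equation}\label{birth}
\nu\lesssim\Theta:=K_2\kappa(w+\omega^*)+r+\ve,\qquad \|r\|\lesssim R:=\kappa N+Y+e,
\end{equation}
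for suitable numbers $r\ge0$ attached to the tubes.

Simplified collisions create no acoustic weight. Collisions of types (a) and (b), and reacting steps away from the walls, create total weight $O(Y+e)$. We put this into $r$. Reflections contribute $O(L\Delta^2w)$.

A tube meets at most $CL$ integer lines, each during a time $O(L\omega^*)$. So the waves emitted by the walls contribute $O(\delta L^2\omega^*+\delta L\ve)$. This is $O(\kappa\omega^*+\ve)$ by \eqref{window}.

It remains to treat type (c). Let $\varrho(\zeta)$ be the total weight of the stationary particles on the line $\zeta$. Its sum over the lines met by the family is $O(L\Delta)=O(\kappa)$. The family meets a given line during a bounded time. The tubes meet it in closed intervals with disjoint interiors, of length $O(L\omega^*)$. A collision with a front $\sigma$ creates weight $O(\varrho(\zeta)|\sigma|)$. Divide $|\sigma|$ among the tubes in proportion to the weight that they receive.

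By symmetry, the flux of left-moving fronts through $\zeta$ is the flux measure of $-\zeta$. So (F2) shows that a tube receives from this line at most
\[
C\varrho(\zeta)(K_2\omega^*+r_\zeta),\qquad\text{where }\|r_\zeta\|\lesssim N.
\]
Summing over $\zeta$ with Minkowski's inequality proves \eqref{birth}. The right side of \eqref{wid} is now also $O(\Theta)$.

\smallskip\emph{Step 2: the total weight of a tube.} Let $m^+$ be the sum of the positive initial strengths in $\cT$, and put $P_\cT=(m^+-K_1\omega(0))_+$. By (F2), $\|P_\cT\|\lesssim P_n$. We have
\[
w=2m^+-m(0)+\nu\le2K_1\omega^*+2P_\cT+|m|+2\nu,\qquad \omega^*\le\omega_*+\alpha|m|+C\Theta .
\]
If $K_2\kappa$ is small, we can absorb the first term of $\Theta$ and obtain
\begin{equation}\label{w1}
w+\omega^*\lesssim\omega_*+|m|+P_\cT+r+\ve .
\end{equation}

Now let $\ell=L$. By \eqref{restart}, $-m\le K_1\omega(L)+Q_\cT+C\ve'$ for numbers $Q_\cT\ge0$ with $\|Q_\cT\|\lesssim Q_{n+1}$. If $m\le0$, then \eqref{wid} gives $\omega(L)\le\omega_*+C\Theta$. If $m>0$, it gives $\omega(0)\le\omega_*+C\Theta$, while $m\le K_1\omega(0)+P_\cT+\nu$. In both cases
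\[
|m|\le K_1\omega_*+P_\cT+Q_\cT+C(\Theta+\ve').
\]
Insert this in \eqref{w1} and absorb again. We find
\begin{equation}\label{w2}
w+\omega^*\le C_1\big(\omega_*+P_\cT+Q_\cT+r+\ve'\big),
\end{equation}
where $C_1$ does not depend on $K_2$.

\smallskip\emph{Step 3: bounds for $Y$ and $N$.} The tube of a tree has $\omega_*=0$. So \eqref{w2} and (F3) give $Y^{1/3}\lesssim P_n+Q_{n+1}+R+o(1)$.

Next take a line, and disjoint time intervals $I_j$ within a time interval of length one. We may assume that some front reaches the line during each $I_j$. The first and last such fronts lie in two trees, possibly equal. Let $\cT_j$ be the tube of the open interval between the terminal points of these trees, omitted if they are equal. Since trees are ordered, the $\cT_j$ form a family.

At the last arrival, the continuation of the first front is within $C_2|I_j|$ of the line, where $C_2\ge1$ bounds the speeds. Hence $\omega_*(\cT_j)\le C_2|I_j|/L$. Every front arriving during $I_j$ lies in $\cT_j$ or in one of the two outer trees. Each particle reaches the line at most once. By (F1), the contributions of the outer trees have $\ell^3$ norm $O(Y^{1/3})$.

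Fix $K_2=\max\{1,C_1C_2\}$, and then take $\kappa$ small. Estimate \eqref{w2} and (F3) yield
\[
N\lesssim P_n+Q_{n+1}+R+Y^{1/3}+o(1).
\]
Since $Y\lesssim\Delta^2Y^{1/3}$, we have $R\lesssim\kappa(N+Y^{1/3})+e$. Absorbing these terms gives \eqref{cY} and
\begin{equation}\label{R}
R\lesssim\kappa(P_n+Q_{n+1})+e+o(1).
\end{equation}

\smallskip\emph{Step 4: proof of \eqref{cP}.} Take disjoint intervals $I_j$ at time $L$. The cells whose atoms lie in $I_j$ fill an interval of length at most $|I_j|+2\ve'$. Let $\cT_j$ be its tube. These tubes form a family, and each is tiled by the tubes of its cells. For the tube of a cell, \eqref{wid} and $\omega(0)\ge0$ give
\[
\alpha\max\{m,0\}\le\omega(L)+C\Big(\nu+\kappa w+\ve+\frac1L\int_0^L\Xi\Big).
\]
All terms on the right except $\ve$ are additive over the tiling. There are $O(1/\ve')$ cells, and $\ve/\ve'=\ve'$. Summing, and using \eqref{restart}, \eqref{birth} and \eqref{w2} for $\cT_j$, we obtain
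\[
\mu_{n+1}^+(I_j)\le\Big(\frac1{\alpha_0}+C\kappa\Big)\frac{|I_j|}L+C\big(\kappa P_{\cT_j}+\kappa Q_{\cT_j}+r_j+\ve'\big).
\]
The first coefficient is less than $K_1$. So (F3) and \eqref{R} give \eqref{cP}.

\smallskip\emph{Step 5: proof of \eqref{cQ}.} Choose the terminal time $\ell\in[L/2,L]$ so that $\Phi(t_n+\ell)\le2\bar\Phi_n$. Let $Y_\ell$ be the analogue of $Y$ for this time. For a tree, $m$ is the strength of its terminal front, which is a shock or has size at most $\ve$. So \eqref{w1} and (F3) give
\[
Y_\ell^{1/3}\lesssim\bar\Phi_n^{1/3}+P_n+R+o(1).
\]

Take disjoint intervals $I_j$ at time $0$. Let $\cT_j$ be the tube strictly between the trees of the two outermost right-moving fronts leaving $I_j$. Then $\omega(0)\le|I_j|/L$ for this tube. Moreover $-\mu_n(I_j)$ is at most $-m+\nu$ plus the contribution of the two outer trees. By (F1), the latter has $\ell^3$ norm $O(Y_\ell^{1/3})$.

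Since $\omega(\ell)\ge0$, estimate \eqref{wid} gives $-m\le2\omega(0)/\alpha_0+C\Theta$. By \eqref{w1},
\[
\nu\lesssim\Theta\lesssim\kappa\big(\omega(0)+|m|+P_{\cT_j}\big)+r+\ve .
\]
For either sign of $m$, the term $\kappa|m|$ can be absorbed, and
\[
-m+\nu\le K_1\omega(0)+C(P_{\cT_j}+r+\ve).
\]
Now (F3) and \eqref{R} give \eqref{cQ}.
\end{proof}

To bound the acoustic waves we need a finer version of \eqref{wid}. We weight the width by
\[
h(U)=1-\frac{2\theta}{\lambda_+-\lambda_-}\,\frac{\partial\lambda_+}{\partial z_-}=1+O(\Delta).
\]
For $K>0$, define the \emph{excess}
\[
E_n=\sum_{\mathfrak c}\Big(\mu_n(\mathfrak c)-K\int_{\mathfrak c}h(U(t_n+,\zeta))\,d\zeta\Big)_+ ,
\]
where the sum is over one period of the cells of the restart at $t_n$.

\begin{proposition}\label{excess}
Suppose also that $J_n\le2a$, where $\sqrt\delta\le a\le\Delta$ and $\Delta^2\le a$. Take $K=\sqrt{a\Delta}$. For large $\iota$,
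\begin{gather}
(1+\alpha_0KL)E_{n+1}\le E_n+CKL(K+\kappa\Delta),\label{E}\\
V_{n+1}\lesssim E_{n+1}+K.\label{V}
\end{gather}
\end{proposition}

\begin{proof}
By Lemma \ref{cubic}, the stationary particles have total weight $O(a)$. Hence the acoustic weight born in the window is
\[
\bar\nu\lesssim L(a\Delta+\Delta^3+\delta+k\Delta)\lesssim LK^2 .
\]

For a cell $\mathfrak c$ at time $L$, let $I_{\mathfrak c}(t)$ be the integral of $h(U)$ over the section of its tube. Between events, $I_{\mathfrak c}'$ equals $O(\ve)$ plus the sum of $[h\lambda_+]-\dot\zeta[h]$ over the fronts inside, where $\dot\zeta$ is the speed of the front. A right-moving front contributes $\alpha\sigma+O(\kappa|\sigma|)$. A left-moving front contributes
\[
\Big(\frac{\partial\lambda_+}{\partial z_-}+(\lambda_+-\lambda_-)\frac{\partial h}{\partial z_-}\Big)\sigma+O(\Delta|\sigma|)=O(\Delta|\sigma|),
\]
by the choice of $h$. Every other transversal front contributes at most a constant times its size. The reacting steps change the $I_{\mathfrak c}$ by $O(kL)$ in total. There are $O(1/\ve')$ cells, so
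\begin{equation}\label{wsum}
\sum_{\mathfrak c}\big|I_{\mathfrak c}(L)-I_{\mathfrak c}(0)-\alpha Lm_{\mathfrak c}\big|\lesssim L(\bar\nu+\kappa\Delta+a)+o(1).
\end{equation}

Let $\sum'$ denote the sum over the cells that contribute to $E_{n+1}$. By \eqref{restart},
\[
E_{n+1}\le\sum\nolimits'\big(m_{\mathfrak c}-KI_{\mathfrak c}(L)\big)+o(1),\qquad E_{n+1}\le\sum\nolimits'm_{\mathfrak c}+o(1).
\]
Each initial front of these tubes comes from a cell of the previous restart lying within $\ve$ of their initial sections. Therefore
\[
\sum\nolimits'\big(m_{\mathfrak c}(0)-KI_{\mathfrak c}(0)\big)\le E_n+C\ve/\ve'=E_n+o(1).
\]
Combining these inequalities with \eqref{wsum} gives
\[
E_{n+1}\le E_n+\bar\nu-\alpha_0KLE_{n+1}+CKL(\bar\nu+\kappa\Delta+a)+o(1).
\]
Since $KL\le1$ and $a\le K$, this proves \eqref{E}.

On one period the mass of $\mu_{n+1}^+$ is at most $E_{n+1}+3K$. The jumps of $z_+$ over a period add up to zero. So by \eqref{curve}, the signed mass of $\mu_{n+1}$ is $O(J_{n+1}+\delta+\Delta^3)=O(a)$. This proves \eqref{V}.
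\end{proof}

\subsection{Global estimates of the approximate solutions}\label{global}

\begin{proposition}\label{glob}
Given $\cO$ and $X$, there are $\delta_0$ and $C$ with the following property. Suppose that $\delta\le\delta_0$ and
\[
|g_\pm'|+|g_\pm''|\le\delta,\qquad k\le\delta,\qquad kx_{\max}\le X,\qquad \TV U_0+\sup|v_0|\le\sqrt\delta .
\]
Suppose also that $0\le Z_0\le1$ and that the mean state of $U_0$ lies in $\cO$. Then, for large $\iota$, the scheme is defined and satisfies \eqref{tv} up to the first $t_n$ at which $t_n\ge x_{\max}$ or the mean state is outside $\cO$. The lengths of the windows depend only on the past.
\end{proposition}

\begin{proof}
Put $\mathcal S(x)=\int_0^1S\,d\psi+kx$. Among the fronts, only shocks change the integral, and they increase it at a rate comparable to $\Phi$. By Lemma \ref{react},
\begin{equation}\label{clock}
\int_{x'}^x\Phi+k(x-x')\lesssim\mathcal S(x)-\mathcal S(x')+o(1).
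\end{equation}

We group the windows into \emph{stages}, using a large constant $D$ and a small constant $\tau_0$. Suppose that a stage starts at $t_{n_0}$ with $V_{n_0}+J_{n_0}\le a$, where $a\ge\sqrt\delta$ is sufficiently small. Throughout this stage we take
\[
\Delta=Da,\qquad L=\lfloor\kappa/\Delta\rfloor,\qquad K=\sqrt D\,a .
\]
The stage ends at the first $t_n$ with $\mathcal S(t_n)-\mathcal S(t_{n_0})\ge\tau_0$, unless the construction stops earlier. In one window $\mathcal S$ increases by $O(L\Delta^3+kL)+o(1)$, which is less than $\tau_0$ for small $a$. We claim that during the stage, including its endpoint,
\begin{equation}\label{boot}
J_n\le2a,\qquad V_n+J_n\le\Delta .
\end{equation}

Suppose this holds for $n_0\le n<n'$. Cube \eqref{cP} and \eqref{cQ}, and sum over these windows. Let $\mathsf P$ and $\mathsf Q$ be the sums of $P_n^3$ and $Q_n^3$ over $n_0\le n\le n'$. The end terms $P_{n_0}^3$ and $Q_{n'}^3$ are $O(\Delta^3)$. By \eqref{clock}, we have $\sum e\lesssim\tau_0\Delta$, $\sum e^3\lesssim\Delta^3$ and $\sum\bar\Phi_n\lesssim\tau_0/L$ for large $\iota$. Hence
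\[
\mathsf P\lesssim\kappa^3(\mathsf P+\mathsf Q)+\Delta^3,\qquad \mathsf Q\lesssim\tau_0/L+\mathsf P+\kappa^3\mathsf Q+\Delta^3 .
\]
For small $\kappa$ this gives $\mathsf P+\mathsf Q\lesssim\tau_0\Delta/\kappa+\Delta^3$. By \eqref{J} and \eqref{cY},
\begin{equation}\label{Jfin}
J_{n'}\le a+C\big(\tau_0D/\kappa+D^3a^2\big)a .
\end{equation}
Also $E_{n_0}\le a$, so \eqref{E} and induction give $E_{n'}\lesssim K+\kappa\Delta$. By \eqref{V},
\begin{equation}\label{Vfin}
V_{n'}\le C\big(D^{-1/2}+\kappa\big)\Delta .
\end{equation}
Choose first $\kappa$ small, then $D$ large, then $\tau_0$ small, and finally the upper bound on $a$. Then \eqref{Jfin} and \eqref{Vfin} give \eqref{boot} for $n'$.

The first stage starts with $a=C\sqrt\delta$, and each new stage starts with $Da$ in place of $a$. As long as the construction runs, $|\mathcal S|\le C+X$. So the number of stages is bounded in terms of $\cO$ and $X$ alone. All the values of $a$ are therefore $O(\sqrt\delta)$, and they are small enough if $\delta_0$ is small. Lemma \ref{scheme} now gives \eqref{tv}.
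\end{proof}

The approximate solutions are consistent. An acoustic front violates the Rankine--Hugoniot conditions by $O(\ve|\sigma|)$, and a stationary front by $O(|d|)$. A restart changes $U$ by $O(\ve)$, and the reacting steps form a Riemann sum. So for every Lipschitz function $f$,
\begin{equation}\label{weak}
\Big[\int_0^1Wf\,d\psi\Big]_{x'}^{x}+\int_{x'}^x\big[Hf\big]_{\psi=0}^{\psi=1}=\int_{x'}^x\!\!\int_0^1\big(Wf_x+Hf_\psi+kGf\big)+o(1).
\end{equation}
The error is uniform for bounded Lipschitz norms. On the walls, $\tan\theta=g_\pm'+o(1)$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $B^0$ and $S^0$ be the values of $B$ and $S$ at $U^0$. Define $\cO$ by the following inequalities, evaluated at $v=0$ and $u>0$:
\begin{gather*}
M>\frac{1+M_*}2,\qquad \frac{A_0}2<\frac1{\rho u}<\frac2{A_0},\\
\frac{B^0}2<B<2B^0+q_0,\qquad S>S^0-1 .
\end{gather*}
The conditions on $M$ and $B$ bound $u$ above and below. The condition on $\rho u$ then bounds $\rho$. The conditions on $B$ and $S$ bound $p$ above and below. So $\cO$ is admissible in Section \ref{s2}.

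Let $x_{\max}$ be finite. The approximate solutions satisfy \eqref{tv} and are Lipschitz in $x$ with values in $L^1$, up to $o(1)$. Along a subsequence they stop at the same integer, and by Helly's theorem they converge in $L^1$ on every section. By \eqref{weak}, the limit solves \eqref{lag} with the given inflow. The first component of \eqref{weak} shows that it satisfies the wall conditions. The entropy inequality follows from Lemma \ref{react}, because no front decreases $S$ in time. Setting $y=g_-(x)+\int_0^\psi(\rho u)^{-1}$ gives an entropy solution in the duct.

For this solution, $\int(\rho u)^{-1}d\psi=g_+-g_-$. The integral of $B+q_0Z$ is constant, that of $Z$ is nonincreasing and lies in $[0,1]$, and that of $S$ is nondecreasing. By \eqref{tv}, the mean state can therefore leave $\cO$ only by violating the condition on $M$. If it does, then $M<M_*$ on the whole section.

If $k=0$, the constants do not depend on $x_{\max}$. Either one of the solutions stops before its $x_{\max}$, or we let $x_{\max}\to\infty$ and apply Helly's theorem again.
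\end{proof}

\section{Error estimate for the quasi-one-dimensional model with friction}\label{s4}

We now assume the hypotheses of Theorem \ref{thm2}. Constants may depend on $X$, $\bar g_\pm$, $U_A$ and the law of $\eta$.

\subsection{The quasi-one-dimensional model}
Each $\Gamma_{ij}$ is Lipschitz and vanishes outside $[-\ell_0,\ell_0]$. So $\cF$ is locally Lipschitz. It is nonnegative because
\[
\cF(\Lambda)=\lim_{N\to\infty}\frac1N\int_0^1\bE\Big(\sum_{n=1}^N\eta_-'(x+2n\Lambda)-\eta_+'\big(x+(2n+1)\Lambda\big)\Big)^2dx .
\]

For $v=0$ we have $B=\frac12u^2+\frac{\gamma}{\gamma-1}u(W_2-u)$, and the larger root $u$ is the supersonic one. Thus a supersonic state with $v=0$ is a smooth function of $\mathbf w=(W_1,W_2,W_4,W_5)$. Since $\rho uA=1$, system \eqref{model} is the ordinary differential equation
\begin{equation}\label{ode}
\frac{d\mathbf w}{d\xi}=\mathbf f(\xi,\mathbf w):=\Big(A',\ pA'-\frac{\rho u^2}\beta\cF(\beta W_1),\ G_4,\ G_5\Big),
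\end{equation}
whose right side is Lipschitz near the orbit of $U_A$.

Let $\cO$ be a small neighbourhood of the projection of this orbit. We apply Proposition \ref{glob} with $x_{\max}=X\delta^{-2}$, and with a fixed multiple of $\delta$ in place of $\delta$. Let $U$ be the approximate solution and $x_*$ the integer at which it stops. Let $\fF_x$ be the $\sigma$-field generated by $\eta$ on $(-\infty,x]$. By the construction of the scheme, $x_*$ is a stopping time, and $U(x,\cdot)$ is $\fF_x$-measurable on $\{x\le x_*\}$.

\subsection{Integral identities for the averages}
Let $\bar{\mathbf w}(x)$ be the average of $\mathbf w(U)$ over $\psi$. Let $\bar U(x)$ be the corresponding supersonic state with $v=0$. By \eqref{tv},
\begin{equation}\label{osc}
|U(x,\psi)-\bar U(x)|\lesssim\sqrt\delta .
\end{equation}
Write $p_-$ and $p_+$ for the pressures on the walls. Taking $f=1$ in \eqref{weak} gives, up to $o(1)$,
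\begin{equation}\label{means}
\begin{aligned}
\bar W_1(x)&=A(\delta^2x)+O(\delta),\\
\bar W_2(x)&=\bar W_2(0)+\int_0^x(p_+g_+'-p_-g_-')\,dx',\\
\bar W_i(x)&=\bar W_i(0)+\delta^2\int_0^x\big(G_i(\bar U)+O(\sqrt\delta)\big)\,dx',\qquad i=4,5 .
\end{aligned}
\end{equation}
In particular $\bar U$ changes by $O(\delta)$ over a bounded distance. By \eqref{osc}, the slow parts of the walls contribute
\[
\delta^2\int_0^x\bar p\,A'(\delta^2x')\,dx'+O(\sqrt\delta)
\]
to $\bar W_2$, for $x\le x_{\max}$. It remains to evaluate the drag $\delta\int(p_+\eta_+'-p_-\eta_-')$.

\subsection{The drag of the rough walls}
Let $\chi_j(x)=(1-|x-j|)_+$. For an integer $j\ge2\ell_0+1$, put $x_0=j-1-2\ell_0$. In this subsection a bar denotes a value at $\bar U(x_0)$. Define
\[
\lambda=\frac{\bar\rho\bar u}{\bar\beta},\qquad \Lambda=\frac1\lambda=\bar\beta\bar W_1,\qquad \pi=\frac{\bar\beta\,(p-\bar p)}{\bar\rho\bar u^2},\qquad b_\pm=\chi_j\eta_\pm' ,
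\]
and let $\pi_\pm$ be the values of $\pi$ on the walls.

\begin{lemma}\label{drag}
There are $\fF_{j+1}$-measurable random variables $\mathfrak m_j$, with $|\mathfrak m_j|\lesssim\sqrt\delta$ and $\bE[\mathfrak m_j\,|\,\fF_{x_0}]=0$, such that on $\{j+1\le x_*\}$
\[
\int(\pi_+b_+-\pi_-b_-)\,dx=-\delta\,\cF(\Lambda)+\mathfrak m_j+O(\delta^{3/2})+o(1).
\]
\end{lemma}

\begin{proof}
We work on the strip $x_0\le x\le j+1$. There $\hat W=W(U)-W(\bar U(x_0))$ is $O(\sqrt\delta)$.

\smallskip\emph{Step 1: the acoustic equations.} As a function of $W$, the pressure has linear part $a_1\hat W_1+a_2\hat W_2+a_4\hat W_4$. By \eqref{gibbs}, $a_1+a_2\bar p=-\bar\rho^2\bar u^3/\bar\beta^2$. Put
\[
\tau=\frac{a_1+a_2p}{a_1+a_2\bar p}\,\tan\theta .
\]
Let $\hat\pi$ and $\hat\tau=v/\bar u$ be the linear parts of $\pi$ and $\tau$ in $\hat W$. Then $N_1=\tau-\hat\tau$ and $N_2=\pi-\hat\pi$ are smooth functions of $\hat W$ that vanish to second order. Linear combinations of \eqref{lag} give
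\begin{equation}\label{acoustic}
\hat\pi_x+\lambda\tau_\psi=O(\delta^2),\qquad \hat\tau_x+\lambda\pi_\psi=0,
\end{equation}
in the sense of \eqref{weak}. On the walls, $\tau=\delta\eta_\pm'+O(\delta^{3/2})+o(1)$.

\smallskip\emph{Step 2: a predictable approximation.} Let $\mathsf A$ be the matrix $\partial H/\partial W$ at $\bar U(x_0)$. Let $\hat W^0$ solve $\hat W^0_x+\mathsf A\hat W^0_\psi=0$, with $\hat W^0=\hat W$ at $x_0$ and $\hat W_3^0=0$ on the walls. This function is $\fF_{x_0}$-measurable and is $O(\sqrt\delta)$.

The distribution $\hat W_x+\mathsf A\hat W_\psi$ is a measure of mass $O(\delta)+o(1)$ on the strip. Indeed, a front of size $\varrho$ contributes $O(\sqrt\delta\,\varrho)$ per unit time, apart from its consistency error. The reacting steps contribute $O(\delta^2)$ and the restarts $o(1)$.

The matrix $\mathsf A$ is diagonal in coordinates formed by $\hat\pi\pm\hat\tau$, with speeds $\pm\lambda$, and three variables with speed zero. Add the $L^1$ estimates for these five transport equations, applied to $\hat W-\hat W^0$. The boundary fluxes cancel up to $O(\delta)$, since $\hat\tau=O(\delta)$ on the walls. Thus
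\begin{equation}\label{lin}
\int_0^1|\hat W-\hat W^0|\,d\psi\lesssim\delta+o(1).
\end{equation}
Replacing $N_i(\hat W)$ by $N_i^0=N_i(\hat W^0)$ therefore costs $O(\delta^{3/2})+o(1)$ in $L^1$.

\smallskip\emph{Step 3: duality.} Solve backward the problem
\begin{gather*}
\partial_xf_1+\lambda\partial_\psi f_2=0,\qquad \partial_xf_2+\lambda\partial_\psi f_1=0,\\
f_1=f_2=0\ \text{ for }x\ge j+1,\qquad f_2(x,0)=b_-(x),\qquad f_2(x,1)=b_+(x).
\end{gather*}
The solution is linear in $(b_-,b_+)$ and has bounded Lipschitz norm on the strip. The combinations $f_1\pm f_2$ are constant along lines of speed $\pm\lambda$. Following these lines through their reflections, we find that $f^+=f_1(\cdot,1)$ and $f^-=-f_1(\cdot,0)$ are
\begin{equation}\label{dual}
f^\pm(x)=b_\pm(x)+2\sum_{n>0\ \rm even}b_\pm(x+n\Lambda)-2\sum_{n>0\ \rm odd}b_\mp(x+n\Lambda).
\end{equation}
Test the two equations \eqref{acoustic} with $f_1$ and $f_2$, and use Step 2. The result is
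\begin{equation}\label{ident}
\begin{aligned}
\int(\pi_+b_+-\pi_-b_-)\,dx={}&\Lambda\int_0^1(\hat\pi f_1+\hat\tau f_2)\big|_{x=x_0}\,d\psi\\
&+\iint\big(N_1^0\,\partial_\psi f_1+N_2^0\,\partial_\psi f_2\big)\\
&-\delta\int_{x_0}^{j+1}(\eta_+'f^++\eta_-'f^-)\,dx+O(\delta^{3/2})+o(1).
\end{aligned}
\end{equation}
The three main terms depend only on $U(x_0,\cdot)$ and on $\eta$ up to time $j+1$. They are thus defined whenever $x_0<x_*$, and they are $O(\sqrt\delta)$. Let $\mathfrak m_j$ be their sum plus $\delta\cF(\Lambda)$ if $x_0<x_*$, and let $\mathfrak m_j=0$ otherwise.

\smallskip\emph{Step 4: conditional expectations.} The functions $b_\pm$ have mean zero and are independent of $\fF_{x_0+\ell_0}$. The first two terms in \eqref{ident} are linear in $b_\pm$, with $\fF_{x_0}$-measurable coefficients. So their conditional means vanish.

By \eqref{dual}, the third term is a sum of integrals of products $\eta_i'(x)\,b_{i'}(x+n\Lambda)$. If $x\ge x_0+\ell_0$, the conditional mean of such a product is its ordinary mean with $\Lambda$ frozen. If $x<x_0+\ell_0$, both of these means vanish. In particular the integral of the frozen mean can be extended to all $x\in\mathbb R$.

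The integer translates of $\chi_j$ add up to one, and the law of $\eta$ is invariant under integer shifts. Hence this integral equals $\Gamma_{ii'}(n\Lambda)$. Since $\Gamma_{ii'}(s)=\Gamma_{i'i}(-s)$, formulas \eqref{dual} and \eqref{friction} show that the third term has conditional mean $-\delta\cF(\Lambda)$. Therefore $\bE[\mathfrak m_j\,|\,\fF_{x_0}]=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $x\le\min\{x_*,x_{\max}\}$, and let a subscript $j$ denote a value at $\bar U(j-1-2\ell_0)$. Insert the partition of unity $\chi_j$ into the drag. The pieces near the two ends contribute $O(\delta)$. The sums below run over $2\ell_0+1\le j\le x-1$. Lemma \ref{drag} gives
\begin{align*}
\delta\int_0^x(p_+\eta_+'-p_-\eta_-')={}&\delta\sum_j\bar p_j\int\chi_j(\eta_+'-\eta_-')
-\delta^2\sum_j\Big(\frac{\rho u^2}\beta\cF(\beta W_1)\Big)_j\\
&+\delta\sum_j\Big(\frac{\rho u^2}\beta\Big)_j\mathfrak m_j+O(\sqrt\delta)+o(1).
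\end{align*}
Put $c_j=\int_{j-1}^j(\eta_+-\eta_-)$. Then $\int\chi_j(\eta_+'-\eta_-')=c_{j+1}-c_j$. Summation by parts turns the first sum into
\[
-\delta\sum_j(\bar p_j-\bar p_{j-1})\,c_j+O(\delta),
\]
where the term with the least $j$ is omitted. These summands are $O(\delta^2)$, and they have conditional mean zero given $\fF_{j-1-2\ell_0}$. Together with the third sum they form a sum $\sum_j\mathfrak d_j$ with
\[
|\mathfrak d_j|\lesssim\delta^{3/2},\qquad \mathfrak d_j\ \text{ is }\fF_{j+1}\text{-measurable},\qquad \bE[\mathfrak d_j\,|\,\fF_{j-1-2\ell_0}]=0 .
\]
Here we set $\mathfrak d_j=0$ when $j-1-2\ell_0\ge x_*$.

Along each residue class modulo $2\ell_0+2$, the $\mathfrak d_j$ are martingale differences. The Azuma--Hoeffding inequality \cite{Azu}, in its maximal form, says that a martingale starting at zero with $n$ increments bounded by $b$ exceeds $t$ in absolute value with probability at most $2\exp(-t^2/(2nb^2))$. In our case $nb^2\lesssim\delta$. So there is an event $\Omega_\iota$, of probability at least $1-Ce^{-r^2/C}$, on which all the partial sums of the $\mathfrak d_j$ with $j\le x_{\max}$ are at most $r\sqrt\delta$ in absolute value.

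On this event, for large $\iota$, the identities \eqref{means} become
\[
\bar{\mathbf w}(x)=\mathbf w(U^0)+\delta^2\int_0^x\mathbf f\big(\delta^2x',\bar{\mathbf w}(x')\big)\,dx'+O(r\sqrt\delta).
\]
Compare this with \eqref{ode}. Gronwall's inequality and \eqref{osc} give
\begin{equation}\label{final}
|U(x,\psi)-U_A(\delta^2x)|\le Cr\sqrt\delta\qquad\text{for }x\le\min\{x_*,x_{\max}\}.
\end{equation}
If $r\sqrt\delta$ is small, the mean state stays in $\cO$, and hence $x_*\ge x_{\max}$.

The event that $\Omega_\iota$ occurs for infinitely many $\iota$ also has probability at least $1-Ce^{-r^2/C}$. For each wall in this event, pass to a convergent subsequence of the corresponding approximate solutions, as in the proof of Theorem \ref{thm1}. The limit is an entropy solution on $0<x<X\delta^{-2}$, and it satisfies \eqref{final}. \qed

\end{document}
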